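\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Finsler metrics of positive flag curvature\\ on symmetric spaces of higher rank}
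\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every simply connected irreducible compact symmetric space with positive Euler characteristic carries a Finsler metric of positive flag curvature, whatever its rank. The same holds for every Hermitian symmetric space of compact type. This settles the Finsler version of the generalized Hopf problem for these spaces, which include all complex and quaternionic Grassmannians.

The metrics are obtained by conjugating a Zermelo-type deformation of the symmetric metric by a small contact transformation. They can be chosen uniformly close to the symmetric metric, and their geodesic flows have zero topological entropy.
\end{abstract}

\section{Introduction}

A compact symmetric space of rank at least two has nonnegative curvature, and each of its geodesics lies in a flat torus. The generalized Hopf problem asks whether such a space can carry some other metric whose curvature is positive. Hopf's original question is the case of $S^2\times S^2$. The problem makes equally good sense for Finsler metrics and their flag curvature.

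In Riemannian geometry it has recently been solved for a few products of two spheres. Brendle and Hung~\cite{BH} constructed a positively curved metric on $S^2\times S^2$. Guo, Fang and Lu~\cite{GFL1,GFL2} did so on $S^2\times S^3$ and $S^3\times S^3$, and Li and Petersen~\cite{LP} on $S^7\times S^7$. See the introduction of~\cite{GG} for the other known examples, old and new.

In Finsler geometry the work has concentrated on homogeneous metrics~\cite{XDHH,XZ}, and a symmetric space of higher rank has no invariant Finsler metric of positive flag curvature, see~\cite{XZ}. Xu and Deng~\cite{XD} found nonnegatively curved metrics on certain products that satisfy a weaker, flag-wise, positivity condition. We know of no earlier metric of positive sectional or flag curvature on an irreducible symmetric space of higher rank.

Our Finsler metrics are smooth and strongly convex off the zero section, and need not be reversible. Call an irreducible symmetric space \textit{elementary} if it is Hermitian, a quaternionic Grassmannian, or of rank one. We prove the following.

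\begin{theorem}\label{main}
Let $M$ be a simply connected compact symmetric space with $\chi(M)>0$. Assume that at most one irreducible factor of $M$ is not elementary. Then $M$ admits a Finsler metric of positive flag curvature.
\end{theorem}

For irreducible spaces the second assumption is empty, so Cartan's classification gives:

\begin{corollary}
The following spaces admit Finsler metrics of positive flag curvature:
\begin{enumerate}
\item[(a)] all complex and quaternionic Grassmannians, and all even-dimensional Grassmannians of oriented real subspaces;
\item[(b)] the spaces $\mathrm{Sp}(n)/\mathrm{U}(n)$ and $\mathrm{SO}(2n)/\mathrm{U}(n)$;
\item[(c)] the ten exceptional irreducible spaces with $\chi>0$, for example $G_2/\mathrm{SO}(4)$.
\end{enumerate}
\end{corollary}

There is no restriction on the number of elementary factors. In particular:

\begin{corollary}
Every Hermitian symmetric space of compact type admits a Finsler metric of positive flag curvature. For instance, this holds for $(S^2)^k$ for every $k$.
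\end{corollary}

The metrics stay close to the symmetric one, both in size and in their dynamics.

\begin{theorem}\label{close}
Given $\delta>0$, the metric $F$ in Theorem~\ref{main} can be chosen such that $(1-\delta)|\cdot|\le F\le(1+\delta)|\cdot|$, where $|\cdot|$ is the symmetric metric, and such that its geodesic flow has zero topological entropy.
\end{theorem}

The main idea is taken from Bryant, Foulon, Ivanov, Matveev and Ziller~\cite[\S6]{BFIMZ}, who also refer to a similar example of Rademacher. They start with a Katok metric on $S^2$, that is, a Zermelo deformation of the round metric~\cite{Katok,Ziller}. They compose its Hamiltonian with a symplectic map that does not come from a diffeomorphism of $S^2$. The flow is unchanged up to conjugacy, but two closed geodesics that had the same image move apart.

In their example the curvature is positive from the start. We use the same operation to create curvature. Geodesics that run through one flat in different directions are moved off it by different amounts, and this produces positive curvature at second order. The Zermelo deformation confines the short closed geodesics, which are the only obstacle, to finitely many tori.

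The contact transformation has to be chosen so that no negative curvature appears. Here we were guided by two earlier ideas. Lempert and Sz\H{o}ke~\cite{LS} showed that the curvature is nonnegative when the Jacobi fields define a holomorphic map of the upper half-plane into the Siegel domain. Structures of this kind can be deformed by moving a totally real submanifold, as in~\cite{DK,LM}, and the first order effect is a Hilbert transform. We use only a second order algebraic version of this picture, which we prove directly. The description of curvature by curves of Lagrangian subspaces is standard, see~\cite{AZ,AD}, and the kernel in Lemma~\ref{criterion} is Loewner's.

In Section~\ref{jacobi} we reduce the theorems to two propositions about vector fields on $M$. The first is proved in Section~\ref{hilbert}, and the second in Section~\ref{closed}. At the end of Section~\ref{closed} we discuss the cases that remain open.

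\section{Jacobi curves and Zermelo deformations}\label{jacobi}

We write tangent vectors to $T^*M$ as pairs $(y,p)$ of horizontal and vertical components, with
$\omega((y,p),(y',p'))=\la p,y'\ra-\la p',y\ra$. The vertical distribution is denoted by $V$.

Let $H>0$ be smooth and positively homogeneous of degree one on $T^*M\setminus0$, with flow $\varphi_t$, and let $\Sigma=\{H=1\}$. The \textit{Jacobi curve} at $z\in\Sigma$ is $\Lambda(t)=d\varphi_{-t}(V_{\varphi_tz})$. For a section $\eta(t)\in\Lambda(t)$ put
$$
k(t,s)=\frac{\omega(\eta(t),\eta(s))}{t-s},\qquad \cK(\eta)=\partial_t\partial_sk(0,0).
$$

\begin{lemma}\label{criterion}
Suppose that $\cK(\eta)>0$ for all $z\in\Sigma$ and all sections $\eta$ tangent to $\Sigma$ with $(\eta(0),\dot\eta(0))\ne0$. Then $H$ is dual to a Finsler metric of positive flag curvature.
\end{lemma}

\begin{proof}
If $\eta(t)=t\eta_1(t)$, then $\cK(\eta)$ is the fiberwise Hessian of $H$ evaluated on $\eta_1(0)$. So the fibers of $\Sigma$ are strongly convex, and $H$ is dual to a Finsler metric.

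Use a parallel orthonormal frame along the geodesic~\cite{BCS}. Then $\eta(t)$ is the normal Jacobi field $J_t$ with $J_t(t)=0$ and $J_t'(t)=p(t)$, and $\omega$ is the Wronskian. If $R$ is the curvature operator, then up to terms of third order
$$
k(t,s)=\frac{\la p(s),J_t(s)\ra}{s-t}=\la p(s),p(t)\ra-\tfrac16(s-t)^2\la Rp,p\ra .
$$
Thus $\cK(\eta)=|\dot p|^2+\frac13\la Rp,p\ra$ at $t=0$, and $R$ is positive definite.
\end{proof}

In this lemma we may replace $\varphi_t$ by a Hamiltonian flow that differs from it on $\Sigma$ by a positive time factor, constant along each orbit. This only rescales $t$ and changes $\eta(t)$ by multiples of the flow direction, which is $\omega$-orthogonal to $T\Sigma$.

From now on $M=G/K$ is as in Theorem~\ref{main}, with $G$ compact, semisimple and simply connected. For general facts see~\cite{Helgason}. Each $x\in M$ gives an involution $\theta_x$ and a decomposition $\fg=\fk_x\oplus\fm_x$. The condition $\chi(M)>0$ says that $\theta_x$ is inner. We identify $T_x^*M$ and $T_xM$ with $\fm_x$ by an invariant inner product, so that $z=(x,\xi)\mapsto\xi$ is the moment map. Fix a maximal torus $T$ with Lie algebra $\ft$. Roots and weights are regarded as real linear forms on $\ft$. For a skew-symmetric operator $X$ we write $|X|=\sqrt{-X^2}$.

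Let $W\in\ft$ with $|W|\le\frac14$. Let $\Psi$ be a smooth, even, convex, $\Ad$-invariant function on the ball of radius $3$ in $\fg$ that is $C^1$-close to $\Psi_0(\xi)=\frac12|\xi|^2$. We do not assume that $\Psi$ is strictly convex. Consider the hypersurface
$$
\Sigma=\{\Psi(\xi)+\la W,\xi\ra=\tfrac12\},
$$
and let $H$ be the homogeneous function of $\xi$ that equals $1$ on it. The term $\la W,\xi\ra$ is the Zermelo deformation by the Killing field $W$.

The vector $v=\nabla\Psi(\xi)$ lies in $\fm_x$ and commutes with the centralizer of $\xi$. The flow of $\Psi(\xi)+\la W,\xi\ra$, which we denote by $\varphi_t$ from now on, is
$$
\varphi_t(z)=g_tz,\qquad g_t=\exp(tW)\exp(tv).
$$
On $\Sigma$ it differs from the flow of $H$ by the factor $\la v+W,\xi\ra>0$, which is constant along orbits.

We trivialize all bundles along an orbit by $dg_t$. The linearized flow is then
\begin{equation}\label{linear}
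\dot y=Ap,\qquad \dot p=\ad v\,\ad\xi\,(y),
\end{equation}
where $A\ge0$ is the Hessian of $\Psi$ on $\fm_x$. On the space of a root $\alpha$ with $\alpha(\xi)\neq0$ we have $A=\alpha(v)/\alpha(\xi)$, so this space oscillates with frequency $|\alpha(v)|$.

For $\kappa>0$ let $E_\kappa\subset\fm_x$ be the $\kappa$-eigenspace of $|\ad v|$. Let $N_z=\{e\in\fm_x\mid[v,e]=0\}$ be the space of directions that do not oscillate. For $e\in N_z$ put $\xi_s=\xi+se$. The operator $D_s=|\ad\xi_s|$ preserves $E_\kappa$ and is invertible on it for small $s$. For a vector field $Y$ on $M$ and $b\in E_\kappa$ define
\begin{equation}\label{tau}
\tau_{e,b}(t)=\frac{\partial}{\partial s}\Big|_{s=0}\la\nabla_{g_tD_s^{-1}b}Y,\;g_t\xi_s\ra ,
\end{equation}
where $\nabla Y$ is evaluated at $g_tx$. This is a bounded function of $t$. It is linear in $e$ and vanishes for $e=\xi$.

We call $(-\kappa,\kappa)$ the \textit{gap} of $b$. A \textit{test function} for $b$ is a real Schwartz function whose Fourier transform has compact support in the gap. We say that $Y$ \textit{twists at $z$} if for every $e\in N_z\setminus\R\xi$ there are $\kappa>0$, $b\in E_\kappa$ and a test function $\psi$ for $b$ with $\int\tau_{e,b}\,\psi\,dt\ne0$. If $\tau_{e,b}$ is a trigonometric polynomial, this means that it has a frequency in the gap. We say that $Y$ \textit{twists} $(\Psi,W)$ if it twists at every $z\in\Sigma$.

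\begin{lemma}\label{open}
If $Y$ twists $(\Psi_0,W)$, then $Y'$ twists $(\Psi,W)$ whenever $(Y',\Psi)$ is sufficiently $C^1$-close to $(Y,\Psi_0)$.
\end{lemma}

\begin{proof}
Otherwise the condition fails for $(Y_j,\Psi_j)\to(Y,\Psi_0)$ at points $z_j\to z$ and unit vectors $e_j\to e$ with $e_j\perp\xi_j$. Since $v_j\to\xi$, we have $[\xi,e]=0$. Choose $\kappa,b,\psi$ for $(z,e)$.

Project $b$ to the eigenspaces of $|\ad v_j|$ whose eigenvalues tend to $\kappa$, and add up the corresponding functions~\eqref{tau}. The sums are uniformly bounded and converge locally uniformly to $\tau_{e,b}$. For large $j$ their integrals against $\psi$ vanish, which is a contradiction.
\end{proof}

Theorems~\ref{main} and~\ref{close} follow from the next two statements.

\begin{proposition}\label{analytic}
Suppose that some vector field twists $(\Psi_0,W)$. Then there are $\Psi$ arbitrarily $C^1$-close to $\Psi_0$, and homogeneous symplectomorphisms $\Phi$ of $T^*M\setminus0$ arbitrarily close to the identity, such that $H\circ\Phi^{-1}$ is dual to a Finsler metric of positive flag curvature.
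\end{proposition}

\begin{proposition}\label{exists}
There are arbitrarily small $W\in\ft$ for which some vector field twists $(\Psi_0,W)$.
\end{proposition}

Indeed, the bounds in Theorem~\ref{close} hold once $W$, $\Psi-\Psi_0$ and $\Phi-\mathrm{Id}$ are small. The geodesic flow is conjugate to the flow of $H$. By~\eqref{linear} the differential of this flow grows at most polynomially, so its entropy vanishes.

\section{The Hilbert transform and the proof of Proposition~\ref{analytic}}\label{hilbert}

We will take $\Phi$ to be generated, to first order, by the Hilbert transform of $\la Y,\xi\ra$ along the flow. For $\Psi_0$ this transform is discontinuous where a frequency changes sign. We therefore choose $\Psi$ so that each relevant frequency stays at zero on an open set before it changes sign.

\begin{lemma}\label{plateau}
Let $\cL$ be a finite set of affine functions on $\ft$. There are functions $\Psi$ as above, arbitrarily $C^1$-close to $\Psi_0$, such that every point of $\ft$ of norm less than $3$ has a neighborhood on which no function $\ell\circ\nabla\Psi$, $\ell\in\cL$, takes both signs.
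\end{lemma}

\begin{proof}
Enlarge $\cL$ so that it is invariant under the Weyl group and under $v\mapsto-v$. Let $q_0$ be a polyhedral convex function on $\ft$ with the same symmetries that is close to $\frac12|v|^2$ on a large ball. Put $q=q_0+\delta\sum_{\ell\in\cL}|\ell|$ with $\delta>0$ small. The Legendre transform $\Psi_1$ of $q$ is piecewise affine on the ball of radius $4$.

On each subdifferential $\partial\Psi_1(\xi)$ the function $q$ is affine. Hence so is each convex summand $|\ell|$, and $\ell$ does not take both signs there. Since $\Psi_1$ is piecewise affine, $\partial\Psi_1(\xi')\subset\partial\Psi_1(\xi)$ for $\xi'$ near $\xi$. By compactness there is $r>0$ such that, on any ball of radius $r$ with center of norm at most $3$, all gradients of $\Psi_1$ lie in one subdifferential. The convolution $\Psi$ of $\Psi_1$ with a radial bump function of radius less than $r/2$ therefore has the required property.

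The function $\Psi$ is convex and uniformly close to $\Psi_0$, hence $C^1$-close to it. Finally, a smooth convex function on $\ft$ that is invariant under the Weyl group has an $\Ad$-invariant extension to $\fg$ that is smooth~\cite{Dadok} and convex~\cite{Lewis}.
\end{proof}

We always include the roots in $\cL$. If $\alpha(\xi_0)=0$, then $\alpha\circ\nabla\Psi$ is odd under the reflection in $\alpha$ and does not take both signs near $\xi_0$. Hence
\begin{equation}\label{frozen}
\alpha\circ\nabla\Psi\equiv0\quad\text{near every }\xi_0\in\ft\text{ with }\alpha(\xi_0)=0 .
\end{equation}

We say that a function $f$ defined near $\Sigma$ has \textit{nonnegative frequencies} if each derivative of $f\circ\varphi_t$, at each $z\in\Sigma$, is a finite sum of terms $c\,t^je^{i\nu t}$ with $\nu\ge0$. For derivatives of a given order we require the number of terms and the numbers $\nu$ to be bounded independently of $z$.

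Let $\cE$ be a finite-dimensional $G$-invariant space of complex functions on $M$, closed under conjugation. Let $\cW=-\cW$ be a finite subset of $\R$. Consider functions $f(x,\xi)=a(\xi)(x)$, where $a\colon\fg\setminus0\to\cE$ is smooth and homogeneous of degree one, such that
$$
f\circ\exp(tW)=e^{iwt}f\quad\text{on }M\times(\fg\setminus0)
$$
for some $w\in\cW$. Let $\cF(\cE,\cW)$ be the span of their restrictions to $T^*M\setminus0$. By the Leibniz rule, the Poisson bracket of two elements of $\cF(\cE,\cW)$ lies in $\cF(\cE\cdot\cE,\cW+\cW)$.

\begin{lemma}\label{transform}
Suppose that $\cL$ contains $\lambda+w$ for all weights $\lambda$ of $\cE$ and all $w\in\cW$. Then for each real $f\in\cF(\cE,\cW)$ there is a real $\cH f\in\cF(\cE,\cW)$ such that $\cH f+if$ has nonnegative frequencies.
\end{lemma}

\begin{proof}
First let $f=a(\xi)(x)$ belong to a single $w$. Then
$$
f\circ\varphi_t=\bigl(e^{it\Omega(\xi)}a(\xi)\bigr)(x),
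$$
where $\Omega(\xi)=w-i\,v(\xi)$ and $v(\xi)$ acts on $\cE$ by differentiation. The eigenvalues of $\Omega$ are the numbers $\lambda(v)+w$. We construct a smooth operator $P(\xi)$ on $\cE$ that, for $\xi$ near $\Sigma$, commutes with $\Omega(\xi)$, is $1$ on its positive eigenspaces, and is $0$ on its negative ones.

Fix $\xi_0\in\ft$ with centralizer $L$. Let $U\subset\ft$ be a neighborhood of $\xi_0$ as in Lemma~\ref{plateau}, invariant under the Weyl group of $L$. Decompose $\cE$ under the center of $L$. All weights $\lambda$ of one summand have the same average $\bar\lambda$ under the Weyl group of $L$. If $\lambda\circ\nabla\Psi+w$ is positive somewhere on $U$, then it is nonnegative on $U$. By averaging, $\bar\lambda\circ\nabla\Psi+w$ is then nonnegative and not identically zero on $U$. The same holds with the opposite sign. So no summand carries both a positive and a negative eigenvalue over $U$.

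Let $P_0$ be the projection onto the summands that carry no negative eigenvalue. A point near the orbit of $\xi_0$ has the form $\Ad_g\xi'$, where $\xi'$ is near $\xi_0$ in the Lie algebra of $L$, and the coset $gL$ depends smoothly on the point. Define $P$ there by transporting $P_0$ with $g$. This local solution is unchanged under small rescalings of $\xi$. Now glue the local solutions with an $\Ad$-invariant partition of unity, evaluating everything at $\xi/H(\xi)$. The resulting $P$ is $T$-equivariant and homogeneous of degree zero.

Put $f_+=(P(\xi)a(\xi))(x)$ and $f_-=f-f_+$. Near a given point, $e^{it\Omega}P$ is a Cauchy integral over a contour that encloses only the nonnegative eigenvalues of $\Omega$ at that point. Differentiating this integral shows that $f_+$ has nonnegative frequencies. Likewise $\overline{f_-}$ has nonnegative frequencies.

Extend the decomposition by linearity. For real $f$ put $f'=\frac12(f_++\overline{f_-})$. Then $f=f'+\overline{f'}$, and $\cH f=i(f'-\overline{f'})$ satisfies $\cH f+if=2if'$.
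\end{proof}

We can now define the metric. By Lemma~\ref{open} and the Peter--Weyl theorem, we may assume that the $G$-translates of the twisting field $Y$ span a finite-dimensional space. Then $f=\la Y,\xi\ra$ lies in some $\cF(\cE,\cW)$ that depends only on $Y$ and $W$. Choose $\cL$ so that Lemma~\ref{transform} applies to $(\cE,\cW)$ and to $(\cE\cdot\cE,\cW+\cW)$. Then choose $\Psi$ by Lemma~\ref{plateau}, so close to $\Psi_0$ that $Y$ twists $(\Psi,W)$.

Normalize the Poisson bracket by $[X_a,X_b]=X_{\{a,b\}}$, and put
$$
h_1=\cH f,\qquad h_2=\tfrac12\cH\{h_1,f\}.
$$
Let $\Phi_\eps$ be the time-one map of the homogeneous Hamiltonian $\eps h_1+\eps^2h_2$. The Jacobi curves of $H\circ\Phi_\eps^{-1}$ correspond to the curves
$$
\Lambda_\eps(t)=d\varphi_{-t}\bigl((\Phi_\eps^*V)_{\varphi_tz}\bigr),\qquad z\in\Sigma .
$$
We will show that they satisfy the hypothesis of Lemma~\ref{criterion} for small $\eps>0$.

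Fix $z_0\in\Sigma$. For $z$ near $z_0$ write $\fm_x=\cA\oplus\cZ$, where $\cZ$ is the sum of the eigenspaces of $|\ad\xi|$ whose eigenvalues tend to $0$ as $z\to z_0$. By~\eqref{frozen}, $\ad v$ vanishes on $\cZ$. On $\cA$ the commuting operators
$$
D=|\ad\xi|>0,\qquad Q=|\ad v|=-\ad v\,\ad\xi\,D^{-1}\ge0
$$
depend smoothly on $z$. On the complexified tangent space we use the coordinates
$$
\zeta=p_\cA+iDy_\cA,\qquad\zeta^*=p_\cA-iDy_\cA,\qquad p_\cZ,\qquad y_\cZ,
$$
and we abbreviate $a=(\zeta,p_\cZ)$. By~\eqref{linear}, the flow multiplies $\zeta$ by $e^{iQt}$ and $\zeta^*$ by $e^{-iQt}$, fixes $p_\cZ$, and adds $tAp_\cZ$ to $y_\cZ$.

At $\varphi_tz$ the space $\Phi_\eps^*V$ is a graph $y=S_\eps(t)p$. Here $S_\eps=\eps S_1+O(\eps^2)$ uniformly in $t$, and $-S_1$ is the fiberwise Hessian of $h_1$. So $\Lambda_\eps(t)\otimes\C$ consists of the vectors
\begin{equation}\label{param}
\zeta=e^{-iQt}\bigl(p_\cA+iD(S_\eps p)_\cA\bigr),\quad
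\zeta^*=e^{iQt}\bigl(p_\cA-iD(S_\eps p)_\cA\bigr),\quad
p_\cZ,\quad y_\cZ=(S_\eps p)_\cZ-tAp_\cZ .
\end{equation}
For small $\eps$ it is therefore a graph
$$
\zeta^*=m_\eps(t)a,\qquad y_\cZ=-tAp_\cZ+n_\eps(t)a .
$$
Write $m_\eps=m^0+\eps m^1+\eps^2m^2+\dots$, and similarly for $n_\eps$. Note that $m^0(t)a=e^{2iQt}\zeta$.

\begin{lemma}\label{positive}
For $j\le2$, the functions $m^j(t)$ and $n^j(t)$ are trigonometric polynomials with nonnegative frequencies. The number of their terms, their frequencies and their coefficients are bounded uniformly for $z$ near $z_0$.
\end{lemma}

\begin{proof}
The function
$$
g=\eps(h_1+if)+\eps^2\bigl(h_2+\tfrac i2\{h_1,f\}\bigr)
$$
has nonnegative frequencies. By the Campbell--Hausdorff formula, as operators on complex vector fields,
$$
\exp\bigl(\ad X_{\eps h_1+\eps^2h_2}\bigr)\equiv\exp(\ad X_g)\exp(-i\eps\ad X_f)\pmod{\eps^3}.
$$
Since $f$ is linear on the fibers, $\ad X_f$ preserves vertical vector fields. Thus, modulo $\eps^3$, the operator $\exp(\ad X_g)$ takes any frame of $V\otimes\C$ to a frame of $\Phi_\eps^*V\otimes\C$.

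Near $z$, the distribution $\varphi_t^*V\otimes\C$ is the graph $\zeta^*=e^{2iQt}\zeta$, $y_\cZ=-tAp_\cZ$. It has a frame $Z(t)$ whose $a$-components do not depend on $t$. As $Q\ge0$, all derivatives of $Z(t)$ at $z$ are sums of terms $c\,t^je^{i\nu t}$ with $\nu\ge0$. Hence the same holds, to second order in $\eps$, for the value at $z$ of $\exp(\ad X_{g\circ\varphi_t})Z(t)$, which is a basis of $\Lambda_\eps(t)\otimes\C$ modulo $\eps^3$. The matrix of $a$-components of this basis is constant and invertible at $\eps=0$. Inverting it as a power series in $\eps$ shows that $m^j$ and $n^j$ are sums of such terms.

By~\eqref{param} they are bounded, uniformly in $t\in\R$ and $z$. So no positive power of $t$ occurs, and each coefficient is bounded by the supremum norm.
\end{proof}

Collecting terms, write $m^0+\eps m^1+\eps^2m^2=\sum_{\nu\ge0}e^{i\nu t}m_\nu$. For $w>0$ put
$$
B_w(t)=\sum_{\nu>w}e^{i(\nu-w)t}m_\nu .
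$$
Let $(\cdot,\cdot)$ be the Hermitian product $\la D^{-1}\cdot,\bar{\cdot}\,\ra$ on $\cA\otimes\C$, with norm $\|\cdot\|$. The next lemma says that $\cK$ is a sum of squares up to third order.

\begin{lemma}\label{squares}
Let $\eta(t)$ be a real section of $\Lambda_\eps(t)$ with $a$-component $a(t)$. Then
$$
\cK(\eta)\ge\frac12\int_0^\infty\bigl\|\dot B_w(0)a(0)+B_w(0)\dot a(0)\bigr\|^2dw-C\eps^3\bigl(|a(0)|^2+|\dot a(0)|^2\bigr),
$$
where $C$ is independent of $z$ near $z_0$.
\end{lemma}

\begin{proof}
For complex vectors $\eta,\eta'$ we have
$$
\omega(\eta,\overline{\eta'})=\tfrac i2(\zeta,\zeta')-\tfrac i2(\zeta^*,\zeta'^*)+\la p_\cZ,\overline{y'_\cZ}\ra-\la\overline{p'_\cZ},y_\cZ\ra .
$$
Let $\eta_a(t)\in\Lambda_\eps(t)\otimes\C$ be the vector with $a$-component $a$. We compute modulo $\eps^3$. By Lemma~\ref{positive},
$$
\omega\bigl(\eta_a(t),\overline{\eta_{a'}(s)}\bigr)=(t-s)\la Ap_\cZ,\overline{p'_\cZ}\ra+\sum_{\nu,\nu'\ge0}c_{\nu\nu'}e^{i\nu t-i\nu's},
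$$
where $c_{\nu\nu'}=-\frac i2(m_\nu a,m_{\nu'}a')$ whenever $\nu,\nu'>0$.

Since $\Lambda_\eps(t)$ is real and Lagrangian, this expression vanishes for $t=s$. So the $c_{\nu\nu'}$ with a given value of $\nu-\nu'$ add up to zero. Put $r=\min(\nu,\nu')$. The function $e^{i(\nu-r)t-i(\nu'-r)s}$ depends only on $\nu-\nu'$, and we may therefore subtract it from $e^{i\nu t-i\nu's}$ in every term. The difference is
$$
i(t-s)\int_0^re^{i(\nu-w)t-i(\nu'-w)s}\,dw ,
$$
which vanishes if $r=0$. We obtain
$$
\frac{\omega(\eta_a(t),\overline{\eta_{a'}(s)})}{t-s}=\la Ap_\cZ,\overline{p'_\cZ}\ra+\frac12\int_0^\infty\bigl(B_w(t)a,B_w(s)a'\bigr)\,dw .
$$
Substitute $a=a(t)$ and $a'=a(s)$, apply $\partial_t\partial_s$ at $0$, and use $A\ge0$. The remainder is uniformly $O(\eps^3)$: the left side is smooth in $(z,\eps,t,s)$, and the right side is controlled by Lemma~\ref{positive}.
\end{proof}

We next relate $m^1$ to the twisting condition. For $e\in N_z$, it follows from~\eqref{param} that the $E_\kappa$-component of $m^1(t)e$ is
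\begin{equation}\label{m1}
-2i\,e^{i\kappa t}D\,(S_1(t)e)_{E_\kappa}.
\end{equation}

\begin{lemma}\label{gap}
For $e\in N_z$ and $b\in E_\kappa$, the trigonometric polynomials $-\la S_1(t)e,b\ra$ and $\tau_{e,b}(t)$ have the same terms with frequency in $(-\kappa,\kappa)$.
\end{lemma}

\begin{proof}
Put $z_s=(x,\xi_s)$ and $v_s=\nabla\Psi(\xi_s)$. Both $\xi_s$ and $v_s$ commute with $v$. On the $\kappa$-eigenspace of $|\ad v|$ in $\fg$ we have $\ad\xi_s=\kappa^{-1}\ad v\circ|\ad\xi_s|$ for small $s$. Hence the complex Killing fields
$$
X_s^\pm=\tfrac12(\kappa^{-1}\ad v\mp i)D_s^{-1}b
$$
satisfy $\Ad_{\exp(-tv)}X_s^\pm=e^{\pm i\kappa t}X_s^\pm$, and their lifts to $T^*M$ have the values $Z_s^\pm=\frac12(\mp iD_s^{-1}b,\,b)$ at $z_s$. For $u\in\cF(\cE,\cW)$ put $u^\pm(t)=\partial_s|_{s=0}\,du(dg_tZ_s^\pm)$.

Killing fields commute with the flow of $\Psi$. So $d(u\circ\varphi_t)(Z_s^\pm)$ is the value of $X_s^\pm(u\circ\exp(tW))$ at $\exp(tv_s)z_s$. Its $s$-derivative at $0$ is $e^{\pm i\kappa t}u^\pm(t)$, plus a term that comes from the variation of $v_s$. The first summand is a trigonometric polynomial, and the second is $t$ times a trigonometric polynomial.

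If $u=h_1+if$, it follows that $e^{-i\kappa t}u^-(t)$ has nonnegative frequencies, so $u^-$ has none in the gap. In the same way, if $u=h_1-if$, then $u^+$ has none in the gap. Thus, as far as frequencies in the gap are concerned,
$$
-\la S_1e,b\ra=h_1^++h_1^-=i(f^+-f^-).
$$
Since $i(Z_s^+-Z_s^-)=(D_s^{-1}b,0)$, the right side is $\tau_{e,b}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{analytic}]
Suppose that the hypothesis of Lemma~\ref{criterion} fails for a sequence $\eps_j\to0$. We get points $z_j\to z_0$ and real sections $\eta_j$ tangent to $\Sigma$ with $\cK(\eta_j)\le0$. Normalize $a_j=a_j(0)$ and $\dot a_j=\dot a_j(0)$ by $|a_j|^2+|\dot a_j|^2=1$. Pass to a subsequence along which $(a_j,\dot a_j)$ converges to some $(a,\dot a)$, and all frequencies at $z_j$ converge. By Lemma~\ref{squares}, the function
$$
w\mapsto\sum_{\nu>w}\bigl(i(\nu-w)m_\nu a_j+m_\nu\dot a_j\bigr)
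$$
is $o(\eps_j)$ in $L^2(0,\infty)$. It is affine on each interval that contains no frequency.

Fix $\nu_*>0$, and let $\sum'$ denote the sum over the frequencies that converge to $\nu_*$. Comparing an interval just below $\nu_*$ with one just above it gives
\begin{equation}\label{cluster}
\textstyle\sum'm_\nu a_j=o(\eps_j),\qquad\sum'(i\nu\,m_\nu a_j+m_\nu\dot a_j)=o(\eps_j).
\end{equation}
Let $\kappa>0$ be an eigenvalue of $Q$ at $z_0$. Taking $\nu_*=2\kappa$ and using $m^0=e^{2iQt}$, we see that $a$ and $\dot a$ have no $E_\kappa$-component. So $a$ and $\dot a$ lie in $N_{z_0}\otimes\C$.

The limit of the $1$-jets of the $\eta_j$ is the $1$-jet of a real section $d\varphi_{-t}(0,p(t))$ of $\Lambda_0(t)$, with $a=p(0)$ and $\dot a=\dot p(0)-iQp(0)=\dot p(0)$. Thus $a$ and $\dot a$ are real. Put $e=a$ if $a\ne0$, and $e=\dot a$ otherwise. Tangency to $\Sigma$ gives $\la v+W,e\ra=0$, so $e\in N_{z_0}\setminus\R\xi$.

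Now let $0<\nu_*<2\kappa$. Project~\eqref{cluster} onto the eigenspaces of $Q(z_j)$ whose eigenvalues tend to $\kappa$. This removes the contribution of $m^0$. Divide by $\eps_j$ and pass to the limit. We find that, at $z_0$, the $E_\kappa$-component of $m^1(t)e$ has no term of frequency $\nu_*$. By~\eqref{m1} and Lemma~\ref{gap}, no function $\tau_{e,b}$ has a frequency in the gap of $b$. This contradicts the fact that $Y$ twists at $z_0$.
\end{proof}

\section{Closed orbits and the proof of Proposition~\ref{exists}}\label{closed}

In this section $\Psi=\Psi_0$. Then $v=\xi$, and the curves $\gamma(t)=g_tx$ are geodesics of a Randers metric, each parametrized with constant speed. Formula~\eqref{tau} becomes
\begin{equation}\label{tau0}
\kappa\,\tau_{e,b}(t)=\la\nabla_{g_tb}Y,g_te\ra-\la\nabla_{g_tCb}Y,g_t\xi\ra,\qquad C=-\kappa^{-2}\ad\xi\,\ad e .
\end{equation}
We first show that only short closed orbits need attention.

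\begin{lemma}\label{long}
There is $L_0>0$, independent of $W$, with the following property. A residual set of smooth vector fields twists at every $z\in\Sigma$ that does not lie on a closed orbit of period at most $L_0$.
\end{lemma}

\begin{proof}
Fix $z$ and a unit vector $e\in N_z$ with $e\perp\xi$. Let $\kappa$ be the largest eigenvalue of $|\ad\xi|$ on $\fm_x$. It is bounded below by a constant $\kappa_0>0$ that depends only on $M$. Take $0\ne b\in E_\kappa$. We estimate the rank of the linear map that sends a test function $\psi$ to the functional $Y\mapsto\int\tau_{e,b}\psi\,dt$.

The curve $\gamma$ is a real analytic immersion. It cannot run backwards along an arc of itself. Otherwise an identity $\gamma(\sigma(t))=\gamma(t)$ with $\sigma'<0$ would continue analytically to all of $\R$, and would give $\dot\gamma=0$ at the fixed point of $\sigma$. If $\gamma$ runs forwards along an arc of itself, the orbit is closed. So, apart from periodicity, $\gamma$ returns to a given short arc only at countably many times.

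Suppose that the functional of $\psi$ vanishes. Take vector fields $Y$ that vanish on a short arc of $\gamma$, have a prescribed normal derivative there with values orthogonal to $g_t\xi$, and are supported in thinner and thinner tubes, with $\nabla Y$ bounded. In the limit only the times on the arc contribute, and the second term of~\eqref{tau0} drops out. Note that $b,e\perp\xi$, while $\la\dot\gamma,g_t\xi\ra>0$. If the orbit is not closed, we conclude that $\psi=0$, so the rank is infinite.

If the orbit has minimal period $L$, then $g_{t+L}=g_tg_L$, and we conclude that
$$
\sum_{j\in\Z}\psi(t+jL)\,g_L^j(b\otimes e)=0\quad\text{for all }t .
$$
Project to an eigenspace of the orthogonal map $g_L$ and apply Poisson summation. It follows that $\hat\psi$ vanishes on an arithmetic progression of step $2\pi/L$. So the rank is at least $\frac12(\kappa_0L/\pi-1)$.

Choose $L_0$ so that this number is at least $r=3\dim M$ for $L>L_0$. Off the short orbits we then find test functions $\psi_1,\dots,\psi_r$ with independent functionals. These functionals extend smoothly to all nearby pairs $(z',e')$, commuting or not. To extend them, replace $D_s^{-1}b$ in~\eqref{tau} by $\rho(-\ad^2(\xi'+se'))\,b'$. Here $b'$ is a smooth extension of $b$, and $\rho(x)$ equals $x^{-1/2}$ near $\kappa^2$ and vanishes near the rest of the spectrum.

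The pairs $(z',e')$ form a manifold of dimension less than $r$. By transversality, for an open dense set of $Y$ the $r$ integrals have no common zero on a compact neighborhood of $(z,e)$. When $[\xi',e']=0$, each integral is a sum of integrals of functions $\tau_{e',b''}$ against a test function for $b''$. Countably many such neighborhoods cover all pairs in question.
\end{proof}

Now fix $W\in\ft$, as small as we like, such that no nonzero element of the weight lattice $P$ vanishes on $W$, and
\begin{equation}\label{small}
|\alpha(W)|<\frac{\pi}{2L_0}\quad\text{for all roots }\alpha .
\end{equation}
Call an orbit \textit{short} if it is closed with period $L\le L_0$. The union of the short orbits is compact. By the proof of Lemma~\ref{open}, twisting on this set is an open condition on $Y$. In view of Lemma~\ref{long}, it remains to find one vector field that twists on all short orbits.

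\begin{lemma}\label{short}
If $(x,\xi)$ lies on a short orbit, then $\xi\in\ft$ and $\theta_x\ft=\ft$. The points $x$ with $\theta_x\ft=\ft$ form finitely many $T$-orbits, each a flat torus.
\end{lemma}

\begin{proof}
If the period is $L$, then $\exp(LW)$ fixes $\xi$. By~\eqref{small}, the centralizer of $\exp(LW)$ has Lie algebra $\ft$, so $\xi\in\ft$. The element $\exp(LW)\exp(L\xi)$ fixes $x$ and is thus fixed by $\theta_x$. Since $\theta_x\xi=-\xi$, we get
$$
\theta_x(\exp LW)=\exp(LW)\exp(2L\xi)\in T .
$$
The centralizer of this element has Lie algebra $\theta_x\ft$ and contains $T$. Hence $\theta_x\ft=\ft$.

Let $\fa=\ft\cap\fm_x$. Then $Tx=\exp(\fa)x$ is a flat torus. The inner involutions that act on $\ft$ in the same way as $\theta_x$ form finitely many cosets of $\exp\fa$, and each coset is a single $T$-conjugacy class. The map $x\mapsto\theta_x$ is finite-to-one, and the claim follows.
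\end{proof}

Fix one of these tori $Tx$, and write $\theta=\theta_x$ and $d=\dim\fa$. Let $W_\fa$ be the $\fa$-component of $W$. A root is \textit{real} if $\theta\alpha=-\alpha$ and \textit{imaginary} if $\theta\alpha=\alpha$.

Since $\theta$ is inner, it acts on $\ft$ as an element of the Weyl group. It fixes $\ft\cap\fk_x$ pointwise, so it lies in the Weyl group of the system $\Delta$ of real roots. Thus $\Delta$ is a parabolic subsystem that spans $\fa^*$, and its Weyl group contains $-1$. Its coroot lattice $\Gamma$ is the intersection of $\fa$ with the coroot lattice of $G$. Its weight lattice $P_\Delta$ satisfies $(1-\theta)P=2P_\Delta$, which is the group of characters of $T$ that are trivial on the stabilizer $T_x$.

Each positive real root $\alpha$ gives a line $\R n_\alpha\subset\fm_x$ normal to $\fa$, on which $T_x$ acts by the character $e^{i\alpha}=\pm1$. Let $\Delta'$ be the union of the components of $\Delta$ of type $C_k$, $k\ge1$, where $C_1=A_1$ and $C_2=B_2$. Let $\Delta''$ be the rest. The roots in $2P_\Delta$ are exactly the long roots of $\Delta'$. The positive ones form a basis of the span of $\Delta'$, which we denote by $R_0$.

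\begin{lemma}\label{types}
The system $\Delta''$ is either empty or irreducible, of type $B_n$ with $n\ge3$, $D_n$ with $n\ge4$ even, $E_7$, $E_8$, $F_4$ or $G_2$.
\end{lemma}

\begin{proof}
A parabolic subsystem of an irreducible root system has at most one component not of type $A$. Since $-1$ lies in the Weyl group of $\Delta$, the types $A_k$ with $k\ge2$, $D_k$ with $k$ odd, and $E_6$ do not occur. It remains to see that elementary factors contribute only to $\Delta'$.

This is clear in rank one, and for quaternionic Grassmannians, whose group is of type $C$. On a Hermitian factor the complex structure commutes with $T_x$. It maps that factor's part of $\fa$ injectively into the $T_x$-fixed vectors normal to $\fa$, which are spanned by the $n_\alpha$ with $\alpha\in R_0$. So $R_0$ spans this part of $\fa^*$.
\end{proof}

We have $\exp(X)x=x$ for $X\in\fa$ exactly when $X\in\pi\Gamma$. Hence the short orbits over $Tx$ are given by
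$$
\xi=\xi_u=\frac{\pi}{L}\,u-W_\fa ,
$$
where $u$ runs over a finite symmetric set of primitive vectors of $\Gamma$, and the period $L$ is determined by $\pi|u|/L=\sqrt{1+|W_\fa|^2}$. For each $u$ they pass through all points $\sigma x$, $\sigma\in T$.

By~\eqref{small} and the choice of $W$, a root vanishes on $\xi_u$ only if it is imaginary. Therefore
$$
N_z=\fa\oplus\bigoplus_\beta\fm_\beta ,
$$
where $\beta$ runs over the positive imaginary roots whose root plane $\fm_\beta\cong\C$ lies in $\fm_x$.

We take $Y=0$ on the torus and prescribe its normal derivative. This can be done independently on the finitely many tori. Put $\Theta(\sigma)=\sigma^{-1}\circ(\nabla Y)_{\sigma x}\circ\sigma$. We let $\Theta$ vanish on the orthogonal complement of the lines $\R n_\alpha$. The vectors $\Theta(\sigma)n_\alpha$ will be finite sums of terms of two kinds:
\begin{enumerate}
\item[(i)] $\mathrm{Re}(c\,e^{i\chi}(\sigma))\in\fa$, with $c\in\fa\otimes\C$ and $\chi\in\alpha+2P_\Delta$;
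\item[(ii)] $e^{i\chi}(\sigma)\in\fm_\beta$, with $\chi\in\alpha-\beta+2P_\Delta$.
\end{enumerate}
The conditions on $\chi$ make $\Theta$ equivariant under $T_x$, so it defines a tensor along the torus.

Let $e\in N_z$ have $\fa$-component $e_0$. In~\eqref{tau0}, the vector $Cn_\alpha$ equals $(\alpha(e_0)/\alpha(\xi))\,n_\alpha$ plus vectors in the spaces of the roots $\alpha\pm\beta$, on which $\Theta$ vanishes. So along the orbit through $\sigma x$,
\begin{equation}\label{tau1}
\kappa\,\tau_{e,n_\alpha}(t)=\Bigl\la\Theta\bigl(\sigma\exp t(W+\xi)\bigr)n_\alpha,\;e-\frac{\alpha(e_0)}{\alpha(\xi)}\,\xi\Bigr\ra,\qquad\kappa=\Bigl|\frac\pi L\alpha(u)-\alpha(W)\Bigr|>0 .
\end{equation}
A term of the first kind has the frequencies $\pm\pi\chi(u)/L$. A term of the second kind has the frequencies $\pm(\pi\chi(u)/L-\beta(W))$.

For each pair $\pm u$ choose $\mu_u\in P_\Delta$ that vanishes on $u$ and on none of the other short directions $u'\ne\pm u$. Adding a large even multiple of $\mu_u$ to $\chi$ does not change the frequencies for $\pm u$, but moves them out of all gaps for every $u'\neq\pm u$. We do this to every term introduced for $\pm u$ in Steps 1 and 3 below. Different pairs $\pm u$ then do not interfere with each other.

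\medskip
\textit{Step 1: the directions $\fm_\beta$.} A nonzero element of a coroot lattice is not minuscule, so there is a real root $\alpha$ with $|\alpha(u)|\ge2$. For each $\beta$, add to $\Theta n_\alpha$ a term of the second kind with $\chi(u)\in\{0,1\}$. This is possible since $u$ is primitive.

By~\eqref{small} its frequencies lie in the gap of $n_\alpha$, both for $u$ and for $-u$. They differ from those belonging to any other $\beta$, and from all multiples of $\pi/L$. So the twisting condition holds for every $e\notin\fa$. From now on $e\in\fa$, and only terms of the first kind contribute.

\medskip
\textit{Step 2: the roots in $R_0$.} The map $e\mapsto e-(\alpha(e)/\alpha(\xi))\,\xi$ is an isomorphism from $\fa/\R\xi$ to $\ker\alpha$. Hence, as $c$ runs over $\fa$, pairing with $c$ in~\eqref{tau1} gives every linear form on $\fa/\R\xi$.

For $\alpha\in R_0$ we may use $\chi=0$. Add to $\Theta n_\alpha$ a generic constant vector $c_\alpha\in\fa$. Its frequency is $0$, which lies in every gap. For each of the finitely many $u$, the resulting linear forms on $\fa/\R\xi_u$ have maximal rank. Let $U_u$ be their common kernel. If $\Delta''$ is empty, then $U_u=0$ and we are done. Otherwise $\dim U_u=n-1$, where $n$ is the rank of $\Delta''$, and only the vectors $e\in U_u$ remain.

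\medskip
\textit{Step 3: the roots in $\Delta''$.} Let $P''$ be the weight lattice of $\Delta''$, and let $P''_u\subset P''$ be the annihilator of $u$. Write the $\Delta''$-component of $u$ as a multiple of a primitive vector $u_0$, with $u_0=0$ if that component vanishes. Thus $P''_u$ has rank $n-1$ if $u_0\ne0$, and rank $n$ if $u_0=0$.

Let $R_u$ be the set of positive roots of $\Delta''$ that are even on $u_0$. For each $\alpha\in R_u$ there is $\lambda_\alpha\in P''_u\cap(\alpha+2P'')$. It is nonzero, because $\alpha\notin2P''$. Choose an integral linear form $l$ on $P''_u$ that vanishes on no $\lambda_\alpha$. For a large integer $j$, add to $\Theta n_\alpha$ the term
$$
\mathrm{Re}(c_\alpha e^{i\chi_\alpha}),\qquad\chi_\alpha=\lambda_\alpha+2j\,l(\lambda_\alpha)\,\mu_u .
$$
These terms have frequency $0$ for $\pm u$. By~\eqref{tau1} they define linear maps $U_{\pm u}\to\R^{R_u}$ depending on $\sigma$, and it suffices to make these maps injective.

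They depend on $\sigma$ only through a torus of dimension at most $\operatorname{rank}P''_u$. At each point of this torus, every linear map is obtained by varying the $c_\alpha$. The non-injective maps have codimension $|R_u|-n+2$. So generic $c_\alpha$ work for both signs, provided that
\begin{equation}\label{count}
|R_u|\ge2n-2\ \text{ if }u_0\ne0,\qquad|R_u|\ge2n-1\ \text{ if }u_0=0 .
\end{equation}

Let $q$ be the number of positive roots of $\Delta''$. If $|R_u|=q$, and in particular if $u_0=0$, then~\eqref{count} holds for every type in Lemma~\ref{types}. In general, $n+2|R_u|$ is the dimension of the fixed algebra of an inner automorphism of order at most two of the simple Lie algebra of type $\Delta''$. By the Iwasawa decomposition this dimension is at least $q$. The resulting bound on $|R_u|$ is as follows.
$$
\begin{array}{c|cccccc}
\Delta''&B_n&D_n&E_7&E_8&F_4&G_2\\ \hline
\frac12(q-n)&\frac12n(n-1)&\frac12n(n-2)&28&56&10&2
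\end{array}
$$
So~\eqref{count} holds unless $\Delta''$ is $B_3$ or $D_4$ and some root is odd on $u_0$.

\medskip
\textit{Step 4: the two remaining cases.} Here we change the choice made in Step 3. In standard coordinates $u_0$ has exactly two odd entries, say the first two. Then
$$
R_u=\{\epsilon_1\pm\epsilon_2,\ \epsilon_3\}\ \text{ for }B_3,\qquad R_u=\{\epsilon_1\pm\epsilon_2,\ \epsilon_3\pm\epsilon_4\}\ \text{ for }D_4 .
$$
In both cases the roots in $R_u$ are congruent modulo $2P''$, so we can use one character $\chi$ for all of them.

At least six positive roots of $\Delta''$ are odd on $u_0$, hence nonzero on $u$. Replacing $u$ by $-u$ if necessary, we may assume that at least two of them satisfy $\alpha(u)\alpha(W)>0$.

For $u$, take two roots $\alpha,\alpha'\in R_u$ and real vectors $c,c'\in\fa$ orthogonal to $\xi_u$. Put $c_\alpha=c+ic'$ and $c_{\alpha'}=ic_\alpha$. At every $\sigma$, the two resulting linear forms are obtained from $\la c,\cdot\ra$ and $\la c',\cdot\ra$ by an orthogonal transformation. One such pair of roots suffices for $B_3$, where $\dim U_u=2$. Two pairs suffice for $D_4$, where $\dim U_u=3$.

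For $-u$, take a root with $\alpha(u)\alpha(W)>0$. Add to $\Theta n_\alpha$ the term $\mathrm{Re}((c+ic')e^{i\chi})$, where $\chi=\alpha+2j\mu_u$ and $c,c'\in\fa$ are orthogonal to $\xi_{-u}$. Its frequencies $\pm\pi\alpha(u)/L$ are nonzero, so it does not affect the argument for $u$. They lie in the gap of $n_\alpha$ for $-u$, since there $\kappa=|\pi\alpha(u)/L+\alpha(W)|$. This term contributes to $\tau_{e,n_\alpha}$ unless $\la c,e\ra=\la c',e\ra=0$. As $\dim U_{-u}\le3$, two such roots suffice.

\medskip
The resulting vector field twists on all short orbits. This proves Proposition~\ref{exists}, and with it Theorems~\ref{main} and~\ref{close}. \qed

\begin{remark}
The assumption on the factors of $M$ entered only through Lemma~\ref{types}. With two non-elementary factors $\Delta''$ can be reducible, and the count in Steps 3 and 4 is then no longer sufficient. When $\chi(M)=0$ the real roots need not span $\fa^*$, and our construction on the short orbits breaks down. We do not know whether $\mathrm{SU}(n)$, for large $n$, admits a Finsler metric of positive flag curvature. Nor do we know whether the metrics in Theorem~\ref{main} can be taken to be reversible.
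\end{remark}

\end{document}
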